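\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}

\title{FINITE SIZE CORRECTIONS TO THE PARISI FORMULA: BEYOND THE EXPONENT 2/3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the speed at which the quenched free energy density of the Sherrington-Kirkpatrick model approaches the Parisi value. At zero external field, and at every positive temperature, we prove that the difference is at most of order $N^{-3/4}(\log N)^{3/2}$. The best previous bound in the glassy phase was of order $N^{-2/3}$. This is also the size predicted in the physics literature, so that the prediction cannot hold asymptotically. The proof combines interpolation along minimizing order parameters with a cavity identity for the increments of the local magnetizations. For an arbitrary external field we obtain the rate $N^{-1/2}\log N$.
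\end{abstract}

\section{Introduction}

The free energy of the mean field spin glass of Sherrington and Kirkpatrick \cite{SK} is given, in the infinite volume limit, by the variational formula of Parisi \cite{P}. Guerra and Toninelli \cite{GT} proved that the limit exists. Guerra \cite{G} showed that the Parisi expression is a bound at every size $N$, and Talagrand \cite{T} showed that this bound is attained in the limit. These results, together with the variational principle of Aizenman, Sims and Starr \cite{ASS}, are the subject of Guerra's review \cite{Grev}. Its final theorem identifies the limit, and leaves open the size of the correction at finite $N$.

In the glassy phase, the correction to the free energy density has commonly been expected to be of order $N^{-2/3}$. Billoire \cite{B} found numerical evidence for this exponent. Aspelmeier, Billoire, Marinari and Moore \cite{ABMM} obtained the same exponent for the internal energy, from a picture in which a finite system supports finitely many steps of replica symmetry breaking.

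Rigorous rates in this phase are very recent. Aronow and Lopatto \cite{AL} proved that, at zero field and for $\beta>1$, the correction lies between constant multiples of $N^{-11/12}$ and $N^{-2/3}$. Their upper bound, which matches the prediction, is the best one known to us. For nonzero field there are quantitative results in the replica symmetric region, see \cite{Tbook,KN}, but we know of no polynomial rate valid at all temperatures.

Here we prove that at zero field the correction is $O(N^{-3/4}(\log N)^{3/2})$. Thus $2/3$ is not the true exponent. We do not claim that $3/4$ is optimal. We also prove the rate $N^{-1/2}\log N$ for every temperature and every field.

The frame of the proof is taken from \cite{AL}. It consists in minimizing Guerra's interpolating functional at each value of the interpolation parameter, applying the Brascamp-Lieb inequality at fixed spins to the squared distance between the spins and their conditional means, and comparing nearby overlap levels. The use of fractional moments, of the fifth order bound on their cost, and of Chen's convexity theorem \cite{C} also comes from that paper. We give proofs of the parts of \cite{AL} that we need, apart from standard regularity facts.

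The exponent $2/3$ appears when nearby levels are compared by using only that the squared increment of the magnetization vector is nonnegative. Our main new step shows that this squared increment rarely falls appreciably below its mean. We obtain it from Talagrand's cavity interpolation \cite{Tbook}, applied to a combination of four overlaps of the kind that appears in the stability analysis of de Almeida and Thouless \cite{AT}. The same expansion locates the support of the minimizer where the order parameter is small. No information on the shape of the Parisi measure is needed.

The paper proceeds as follows. Section 2 contains the definitions, and Section 3 the interpolation. In Section 4 we give the convexity estimates and, as a first application, the rate in an external field. Section 5 is devoted to the cavity identity, and Section 6 to two properties of the Parisi functional. In Section 7 we prove the main result, Theorem~\ref{main}. Section 8 discusses consequences and open problems.

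\section{The basic definitions for the model and for the Parisi representation}

For $N\ge2$, $\sigma\in\{-1,1\}^N$ and independent standard Gaussian variables $J_{ij}$, let
$$
H(\sigma)=\frac1{\sqrt{2N}}\sum_{i,j=1}^NJ_{ij}\sigma_i\sigma_j,\qquad
Z_N=\sum_\sigma\exp\Bigl(\beta H(\sigma)+h\sum_i\sigma_i\Bigr).
$$
The covariance of $H$ is $NR_{12}^2/2$, where $R_{12}=\sigma^1\cdot\sigma^2/N$ is the overlap. We put
$$
p_N=\varphi_N(0)=\frac1NE\log Z_N,\qquad
\varphi_N(\lambda)=\frac1{N\lambda}\log EZ_N^\lambda\quad(\lambda>0).
$$
The diagonal terms of $H$ do not affect $p_N$, which is therefore the usual quenched free energy density multiplied by $-\beta$. Throughout, $C$ and $\kappa$ denote positive constants depending only on $\beta$ and $h$, as do the constants in $O(\cdot)$. We write $z_-=\max(-z,0)$.

For $0\le\lambda<1$, let $\cX_\lambda$ be the set of order parameters
$$
x(s)=\lambda+\nu([0,s]),\qquad 0\le s\le1,
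$$
where $\nu$ is a measure of mass $1-\lambda$ on $[0,1]$. It is convex, and compact in $L^1$. The quantile function $q(u)=\inf\{s:x(s)\ge u\}$ maps the Lebesgue measure on $(\lambda,1]$ to $\nu$. Moreover $q(u)\in\supp\nu$ and $x(q(u))\ge u$.

Let $f(s,y)$ solve
$$
f_s+\frac{\beta^2}2\bigl(f_{yy}+x(s)f_y^2\bigr)=0,\qquad f(1,y)=\log2\cosh y,
$$
and define
$$
\cP(x)=f(0,h)-\frac{\beta^2}2\int_0^1s\,x(s)\,ds,\qquad
P_\lambda=\min_{\cX_\lambda}\cP,\qquad P=P_0 .
$$
Guerra's bound \cite{G} states that $p_N\le P$.

We recall that $|f_y|<1$, $0<f_{yy}\le1$, and that each higher derivative in $y$ is bounded uniformly in $x$, see \cite{AC,JT}. The \emph{scalar process} consists of the diffusion
$$
d\xi_s=\beta^2x(s)f_y(s,\xi_s)\,ds+\beta\,dW_s,\qquad\xi_0=h,
$$
followed by a spin $\epsilon=\pm1$ of conditional mean $\tanh\xi_1$. For $\rho(s)=Ef_y(s,\xi_s)^2$, It\^o's formula gives
\begin{equation}\label{rho}
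\rho'=\beta^2Ef_{yy}^2,\qquad
\rho''=\beta^4E\bigl(f_{yyy}^2-2xf_{yy}^3\bigr)\quad\text{a.e.}
\end{equation}
The drift has bounded derivatives in $y$. Hence the transition operators of $\xi$ are bounded, uniformly in $x$, on the space $C_b^2$ of functions bounded together with two derivatives.

\section{Interpolation along the minimizers}

Let $\Sigma$ be either the cube $\{-1,1\}^N$, or a slice $\{\sum_i\sigma_i=n_0\}$ with at least two points. For $0\le c\le\beta^2$ put
$$
\tau=\beta^2-c,\qquad L=Nc .
$$
Given $J$ and $x\in\cX_\lambda$, let $\Phi(s,y)$, $y\in\mathbb R^N$, solve
$$
\Phi_s+\frac c2\bigl(\Delta\Phi+x(s)|\nabla\Phi|^2\bigr)=0,\qquad
\Phi(1,y)=\log\sum_{\sigma\in\Sigma}e^{\sqrt\tau H(\sigma)+y\cdot\sigma}.
$$
The interpolating functional is
\begin{equation}\label{G}
G(c,x)=\frac1{N\lambda}\log Ee^{\lambda\Phi(0,0)}-\frac c2\int_0^1s\,x(s)\,ds,
\end{equation}
where the first term means $N^{-1}E\Phi(0,0)$ if $\lambda=0$. For the cube, $G(0,x)=\varphi_N(\lambda)$ and $G(\beta^2,x)=\cP(x)$, both taken at $h=0$.

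We associate a process to $(c,x)$. First draw $J$ with density proportional to $e^{\lambda\Phi(0,0)}$ with respect to its Gaussian law. Then run
$$
dX_s=c\,x(s)\nabla\Phi(s,X_s)\,ds+\sqrt c\,dW_s,\qquad X_0=0.
$$
Finally draw $\sigma\in\Sigma$ with weights $e^{\sqrt\tau H(\sigma)+X_1\cdot\sigma}$. Averages of functions of $(J,X,\sigma)$ refer to this law. By Girsanov's formula, its density with respect to the Gaussian, Wiener and counting measures is proportional to
\begin{equation}\label{density}
\exp\Bigl(\sqrt\tau H(\sigma)+X_1\cdot\sigma-\int\Phi(s,X_s)\,\nu(ds)\Bigr).
\end{equation}
Let $\cF_s$ be generated by $J$ and by the path up to level $s$, and set
$$
M_s=E(\sigma|\cF_s)=\nabla\Phi(s,X_s),\quad
\Gamma_s=\operatorname{Cov}(\sigma|\cF_s),\quad
A_s=\nabla^2\Phi(s,X_s).
$$
By It\^o's formula, $dM_s=\sqrt cA_s\,dW_s$, and the drifts of $A_s$ and $\Gamma_s$ are $-c\,x(s)A_s^2$ and $-cA_s^2$. Since $A_1=\Gamma_1$, we have, in the order of symmetric matrices,
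\begin{equation}\label{hess}
A_s=x(s)\Gamma_s+\int_{(s,1]}E(\Gamma_t|\cF_s)\,\nu(dt)\ \ge\ x(s)\Gamma_s .
\end{equation}
Let $\sigma^1,\sigma^2$ be conditionally independent copies of $\sigma$ given $\cF_s$. We define
$$
r(s)=ER_{12}=\frac{E|M_s|^2}N,\qquad v(s)=E(R_{12}-s)^2\le4,\qquad V=\int v\,d\nu .
$$
Notice that $r'(s)=cN^{-1}E\Tr A_s^2$.

When $\nu$ has finite support, $\Phi$ is given by iterated Gaussian integrals. At fixed $N$, its spatial derivatives are bounded uniformly in the parameters, and $\Phi$ extends continuously to all $x$, together with these derivatives. We refer to \cite{AC,JT}, and to \cite{AL} for the construction in dimension $N$. If all diffusions are driven by the same Brownian motion, we see that the averages used below are continuous in $c$, in $x$ and in the levels. Hence a relation claimed for arbitrary $x$ has to be checked only for finitely supported $\nu$.

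For such a $\nu$, with atoms $s_1<\dots<s_k$, we use the Derrida-Ruelle cascade with parameters $\lambda,x(s_1),\dots,x(s_{k-1})$. Each vertex of the first generation carries an independent copy of $J$. If $\lambda=0$ there is only one such vertex. Each vertex of generation $j$ carries an independent Gaussian increment of the field, of variance $c(s_j-s_{j-1})$ per site, where $s_0=0$. Replicas are sampled from the resulting Gibbs measure on leaves and spins.

If the last common ancestor of replicas $a$ and $b$ is in generation $j\ge1$, we put $Q_{ab}=s_j$ and $Y_{ab}=R_{ab}-Q_{ab}$. If it is the root, we call the replicas unrelated, and put $Q_{ab}=*$ and $Y_{ab}=0$. We call $(Q_{ab})$ the genealogy. The following facts are classical, see \cite{BS} and \cite[Chapters 2 and 4]{Pan}.
\begin{enumerate}
\item[(i)] The quenched logarithm of the partition function, divided by $N$, is the first term of (\ref{G}) minus $c(1-s_k)/2$.
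\item[(ii)] The averaged law of the genealogy is that of the bare cascade. Given the genealogy of $n$ replicas, the law of $Q_{a,n+1}$ is
$$
\frac1n\Bigl(\lambda\delta_*+\nu+\sum_{b\le n,\ b\ne a}\delta_{Q_{ab}}\Bigr).
$$
\item[(iii)] Given the genealogy, the spins are distributed as the final spins of branching copies of the process above. Copies $a$ and $b$ share $J$ and the path up to level $Q_{ab}$, and then evolve independently. Unrelated copies are independent.
\end{enumerate}

By (i) and Gaussian integration by parts, the contributions to $\partial_cG$ of the interaction, of the field and of the last term in (\ref{G}) are
$$
-\frac14\Bigl(1-\int ER_{12}^2\,d\nu\Bigr),\quad
\frac12\Bigl(1-\int s\,ER_{12}\,d\nu\Bigr),\quad
-\frac14\Bigl(1-\int s^2d\nu\Bigr).
$$
Their sum gives Guerra's identity $\partial_cG=V/4$. Therefore $g(c)=\min_{\cX_\lambda}G(c,\cdot)$ is Lipschitz. At each point of differentiability, $g'(c)=V/4$, with $V$ evaluated at any minimizer. We denote this value of $V$ by $V(c)$.

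By linearizing the equation for $\Phi$, we find that the derivative of $G$ in an admissible direction $\dot x$ is
\begin{equation}\label{variation}
\frac c2\int_0^1\dot x(s)\bigl(r(s)-s\bigr)\,ds .
\end{equation}
For $c>0$, a minimizing $\nu$ is thus carried by the minimum points of $U(s)=\int_s^1(r(t)-t)\,dt$. The point $1$ is not one of them, because $r(1)<1$. Since $U'(0)=-r(0)\le0$, we have $U'=0$ and $U''\ge0$ at every minimum point, including $0$ if it is one. With (\ref{hess}), we have obtained the following statement, which for the cube is due to \cite{AL}.

\begin{theorem}\label{sumrule}
We have
\begin{equation}\label{sum}
g(\beta^2)-g(0)=\frac14\int_0^{\beta^2}V(c)\,dc .
\end{equation}
If $c>0$ and $x$ minimizes $G(c,\cdot)$ on $\cX_\lambda$, then for $s\in\supp\nu$
\begin{equation}\label{contact}
r(s)=s,\qquad
\frac{E\Tr(A_s\Gamma_s)}{N^2}\le\frac1{Lx(s)},\qquad
\frac{E\Tr\Gamma_s^2}{N^2}\le\frac1{Lx(s)^2}.
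\end{equation}
\end{theorem}

\section{Convexity estimates and a first application}

Following \cite{AL}, we consider the centered variable
$$
\ell_s=1-r(s)-\frac{|\sigma-M_s|^2}N .
$$

\begin{lemma}\label{BL}
For every $x\in\cX_\lambda$ and every interval $I\subset(\lambda,1]$,
$$
E\Bigl(\int_I\ell_{q(u)}\,du\Bigr)^2\le\frac4{N^2}\int_IE\Tr\bigl(A_{q(u)}\Gamma_{q(u)}\bigr)\,du .
$$
\end{lemma}

\begin{proof}
Let $\nu$ have finite support, and let $z$ collect $J$ and the normalized increments of $X$ between the atoms. By H\"older's inequality, each step of the recursion preserves convexity, so $\Phi(s,y)$ is jointly convex in $(J,y)$. Let $B_s$ be its Hessian in these variables at $(J,X_s)=\pi_sz$, where $\pi_s$ is linear. By (\ref{density}), the law of $z$ given $\sigma$ has a density $e^{-\Psi}$, with
$$
\nabla^2\Psi=\mathrm{Id}+\int\pi_s^TB_s\pi_s\,\nu(ds).
$$
Put $S=\int_I\ell_{q(u)}du$, and write $s=q(u)$. The derivative of $S$ in a direction $e$ is $\frac2N\int_I(0,\sigma-M_s)\cdot B_s\pi_se\,du$. By the Schwarz inequality,
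$$
(e\cdot\nabla S)^2\le(e\cdot\nabla^2\Psi\,e)\ \frac4{N^2}\int_I(\sigma-M_s)\cdot A_s(\sigma-M_s)\,du .
$$
The Brascamp-Lieb inequality \cite{BrL} states that $\Var(S|\sigma)\le E(\nabla S\cdot(\nabla^2\Psi)^{-1}\nabla S\,|\,\sigma)$. It gives the required bound for $E\Var(S|\sigma)$.

Finally, $E(S|\sigma)$ does not depend on $\sigma$. Indeed, the joint law and $\ell_s$ are invariant under a group acting transitively on $\Sigma$. For the cube this is the group of sign changes $(J_{ij},X_i,\sigma_i)\mapsto(e_ie_jJ_{ij},e_iX_i,e_i\sigma_i)$. For a slice it is the group of permutations of the sites.
\end{proof}

Now let $c>0$, and let $x$ be a minimizer. Take $s<t$ in $\supp\nu$, with $x(s)\ge m>0$, and put
$$
\gamma=\frac1{m\sqrt L},\quad\bar v=v(s)+v(t),\quad
\Delta=M_t-M_s,\quad D_{st}=\frac{|\Delta|^2}N-(t-s).
$$
By (\ref{contact}), $ED_{st}=0$. Conditioning on $\cF_s$ gives
\begin{align*}
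N^2v(s)&=\Var|M_s|^2+2E\,M_s\cdot\Gamma_sM_s+E\Tr\Gamma_s^2,\\
N^2E\ell_s^2&=\Var|M_s|^2+4E\,M_s\cdot\Gamma_sM_s,
\end{align*}
so that
\begin{equation}\label{vl}
v(s)\le E\ell_s^2+\gamma^2,\qquad E\ell_s^2\le2v(s).
\end{equation}
We also have the identity
\begin{equation}\label{increment}
\ell_t-\ell_s=D_{st}+\frac2N(\sigma-M_t)\cdot\Delta .
\end{equation}
Thus $D_{st}=E(\ell_t-\ell_s|\cF_t)$. From (\ref{vl}), (\ref{contact}) and the Schwarz inequality we get
\begin{equation}\label{noise}
ED_{st}^2\le4\bar v,\qquad
\frac{E\,\Delta\cdot\Gamma\Delta}{N^2}\le\gamma(t-s)+2\gamma\sqrt{\bar v}
\quad\text{for }\Gamma=\Gamma_s,\Gamma_t .
\end{equation}

The next lemma shows that only the negative part of $D_{st}$ has to be estimated.

\begin{lemma}\label{cell}
Let $I\subset(m,2m]\cap(\lambda,1]$ be an interval such that $q(I)$ has diameter at most $\delta$. Suppose that, for some $K\ge0$,
$$
E(D_{st})_-^2\le\frac{v(s)+v(t)}{128}+K\qquad\text{for all }s<t\text{ in }q(I).
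$$
Then
\begin{equation}\label{cellK}
\int_Iv(q(u))\,du\le\frac{C\log N}{Lm}+C|I|(K+\gamma\delta).
\end{equation}
In particular, without any assumption on $D_{st}$,
\begin{equation}\label{cell0}
\int_Iv(q(u))\,du\le\frac{C\log N}{Lm}+C|I|\delta^2 .
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{increment}) and (\ref{noise}),
$$
E(\ell_t-\ell_s)_-^2\le\bar v/32+K',\qquad K'=C(K+\gamma\delta+\gamma^2).
$$
Let $b(u)$ be half the distance from $u$ to the boundary of $I$. To bound $\ell_{q(u)}$ from above, average the inequality $\ell_{q(u)}\le\ell_{q(u')}+(\ell_{q(u')}-\ell_{q(u)})_-$ over $u'\in(u,u+b(u))$. To bound it from below, use $(u-b(u),u)$ in the same way. Lemma~\ref{BL} and (\ref{contact}) give
$$
E\ell_{q(u)}^2\le\frac{16}{Lm\,b(u)}+\frac2{b(u)}\int_{|u'-u|<b(u)}\Bigl(\frac{v(q(u))+v(q(u'))}{32}+K'\Bigr)du' .
$$
The kernel $b(u)^{-1}1_{\{|u'-u|<b(u)\}}$ has integral $2$ in $u'$. Its integral in $u$ is at most $6$, because $\frac23b(u')\le b(u)\le2b(u')$ on its support. We integrate over $\{b\ge1/N\}$ and use (\ref{vl}). On the rest of $I$, of length at most $4/N$, we use $v\le4$. Since $|I|\gamma^2\le1/(Lm)$, the result is
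$$
\int_Iv(q(u))\,du\le\frac{C\log N}{Lm}+\frac12\int_Iv(q(u))\,du+C|I|(K+\gamma\delta).
$$
This proves (\ref{cellK}). Since $D_{st}\ge-\delta$, the choice $K=\delta^2$ is always allowed, and (\ref{cell0}) follows.
\end{proof}

These estimates already give a rate in an external field. The field destroys the sign symmetry used in \cite{AL}, and the slices replace it by permutation symmetry. Slices also appear in the identification of the Hopfield free energy in \cite{Hop}.

\begin{theorem}\label{field}
For all $\beta>0$ and $h\in\mathbb R$, we have $0\le P-p_N\le CN^{-1/2}\log N$.
\end{theorem}

\begin{proof}
We may assume $N$ large. Let $x_*$ minimize $\cP$ on $\cX_0$. Take $N$ independent copies of its scalar process, driven by $W$, with final spins $\sigma^*$. Let $M_s^*$ be the conditional mean of $\sigma^*$ at level $s$, so that $E|M_s^*|^2=N\rho_*(s)$. Choose the slice $\Sigma$ with $|n_0-NE\sigma_1^*|\le2$, and take $\lambda=0$.

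Put $m_0=(\log N/L)^{1/2}$. For each dyadic $m\ge m_0$, split $(m,2m]$ into at most $2/\delta$ intervals on which $q$ varies by at most $\delta=(m_0/m)^{2/3}$. By (\ref{cell0}), their contribution to $V(c)$ is at most $Cm_0^{4/3}m^{-1/3}$. The values $u\le2m_0$ contribute at most $8m_0$. Hence $V(c)\le Cm_0$, and (\ref{sum}) gives
\begin{equation}\label{slice}
p_N\ge g(0)+\frac{hn_0}N\ge\min_xG(\beta^2,x)+\frac{hn_0}N-C\sqrt{\frac{\log N}N}.
\end{equation}

Now fix any $x$, and let $Z=\beta W_1+\beta^2\int_0^1x(s)M_s^*ds$. Let $\sigma$ be a point of $\Sigma$ nearest to $\sigma^*$. At $c=\beta^2$, It\^o's formula and the Gibbs variational principle give
\begin{align*}
\Phi(0,0)&\ge E\Phi(1,Z)-\frac{N\beta^2}2\int x\rho_*\,ds\\
&\ge E\,\sigma\cdot Z+\Ent(\sigma|W)-\frac{N\beta^2}2\int x\rho_*\,ds,
\end{align*}
where $\Ent$ is the conditional Shannon entropy. The number $n$ of sites where $\sigma$ and $\sigma^*$ differ satisfies $En^2\le CN$. The set of these sites has entropy at most $\log(N+1)+En\log N$, and $E\max_iZ_i^2\le C\log N$. So we can replace $\sigma$ by $\sigma^*$, and $n_0$ by $E\sum_i\sigma_i^*$, at a cost $C\sqrt N\log N$.

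The resulting expression bounding $\Phi(0,0)+hn_0$ is affine in $x$, with linear part $\frac{N\beta^2}2\int x\rho_*\,ds$. At $x=x_*$ it equals $Nf(0,h)$, with $f$ computed for $x_*$. Therefore
$$
G(\beta^2,x)+\frac{hn_0}N\ge P+\frac{\beta^2}2\int_0^1(x-x_*)(\rho_*(s)-s)\,ds-\frac{C\log N}{\sqrt N}.
$$
The integral term is the derivative of $\cP$ at its minimizer in the direction $x-x_*$, so it is nonnegative. We conclude by (\ref{slice}).
\end{proof}

\section{The cavity identity for the increments}

From now on $h=0$, and $\Sigma$ is the cube. With $\delta^{-1}$ cells, the estimate (\ref{cell0}) gives at best $(L\delta)^{-1}+\delta^2$, whose minimum is of order $L^{-2/3}$. The second part of the following theorem removes the term $\delta^2$.

\begin{theorem}\label{cavity}
There is $\varepsilon_0>0$, depending only on $\beta$, with the following property. Let $\lambda,c>0$, let $x$ minimize $G(c,\cdot)$ on $\cX_\lambda$, and let $\rho$ be computed for this $x$. Then
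\begin{equation}\label{fixed}
|\rho(s)-s|\le C\bigl(v(s)+V+N^{-1}\bigr)\qquad\text{for }s\in\supp\nu .
\end{equation}
If $s<t$ are in $\supp\nu$, $x(s)\ge m$, and $t-s\le\delta\le\varepsilon_0c$, then
\begin{equation}\label{rigid}
E(D_{st})_-^2\le\frac{v(s)+v(t)}{128}+C\Bigl(\gamma\delta+\gamma^2+\frac\delta cV\Bigr).
\end{equation}
\end{theorem}

\begin{proof}
We first prove two inequalities, (\ref{first}) and (\ref{second}), for an arbitrary $x\in\cX_\lambda$ and arbitrary levels. For this purpose we may assume that $\nu$ has finite support, containing $s$ and $t$. The constants will not depend on the number or the masses of the atoms. Put
$$
w=v(s)+v(t)+V+N^{-1}.
$$

\emph{Step 1. The cavity interpolation.} Let $\epsilon=\sigma_N$. A superscript minus means that the last site is omitted from the overlaps, which are still divided by $N$. We keep $Y^-_{ab}=0$ for unrelated replicas. The part of $H$ that couples the last spin to the others is $\epsilon z$, where the Gaussian field $z$ has covariance $R^-_{ab}$ for related replicas, and $0$ otherwise. Replace $z$ by $\sqrt\theta z+\sqrt{1-\theta}z'$, where $z'$ is an independent field on the cascade, of covariance $Q_{ab}$ for related replicas, and $0$ otherwise.

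Fix a genealogy of the first $n$ replicas, with all entries in $\{s,t\}$, and let $E_\theta$ be the average conditioned on it. By (ii), its probability does not depend on $\theta$. Hence, for a bounded function $F$ of the spins and of the genealogy of $n$ replicas, integration by parts gives
\begin{equation}\label{derivative}
\frac d{d\theta}E_\theta F=\tau E_\theta F\Bigl(\sum_{a<b\le n}Z_{ab}-n\sum_{a\le n}Z_{a,n+1}+\frac{n(n+1)}2Z_{n+1,n+2}\Bigr),
\end{equation}
where $Z_{ab}=\epsilon_a\epsilon_bY^-_{ab}$. The same formula, with a larger $n$, applies to functions of more replicas. Only a bounded number of replicas will occur.

At $\theta=1$ we have the original system. At $\theta=0$ the last spin decouples, and its field has variance $\tau+c=\beta^2$ per unit of level. Given the whole genealogy, the $\epsilon_a$ are then independent of the other spins, and are the final spins of branching copies of the scalar process.

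By (ii), the conditional law of each $Q_{ab}$ is a convex combination of point masses at $s$ and $t$ and of $\lambda\delta_*+\nu$. So (iii) gives $E_1Y_{ab}^2\le w$. Since $|Z_{ab}|\le2$, formula (\ref{derivative}) implies $E_\theta F\le CE_1F$ for $F\ge0$. Consequently,
\begin{equation}\label{remainder}
\begin{gathered}
E_\theta(Y^-_{ab})^2\le Cw,\qquad
\Bigl|\frac{d^2}{d\theta^2}E_\theta F\Bigr|\le C\|F\|_\infty w,\\
|E_1FY^-_{ab}-E_0FY^-_{ab}|\le C\|F\|_\infty w .
\end{gathered}
\end{equation}

\emph{Step 2. Two replicas.} Take $t=s$, $Q_{12}=s$ and $F=\epsilon_1\epsilon_2$. Then $E_0F=\rho(s)$, and $E_1F=r(s)$ by symmetry among sites. At $\theta=0$, each term in (\ref{derivative}) is a bounded multiple of $E_0K_{ab}Y^-_{ab}$, where $K_{ab}$ is a function of the genealogy with $|K_{ab}|\le1$. By (\ref{remainder}), this is $E_1K_{ab}Y_{ab}+O(w)$. For related replicas, the mean of $Y_{ab}$ given the genealogy is $r(Q_{ab})-Q_{ab}$. Taylor's formula therefore yields
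\begin{equation}\label{first}
|\rho(s)-r(s)|\le C\Bigl(v(s)+V+\frac1N+|r(s)-s|+\int|r(s')-s'|\,\nu(ds')\Bigr).
\end{equation}
At a minimizer, (\ref{contact}) turns this into (\ref{fixed}).

\emph{Step 3. Eight replicas.} It is enough to consider $\delta=t-s>0$. Take $n=8$, with $Q_{ab}=t$ if $a$ and $b$ are both odd, and $Q_{ab}=s$ otherwise. Define
$$
T=Y_{13}-Y_{14}-Y_{23}+Y_{24}=\frac{(\sigma^1-\sigma^2)\cdot(\sigma^3-\sigma^4)}N-\delta,
$$
and let $T'$ be the same expression for the replicas $5,6,7,8$. Introduce
$$
\psi(y)=\max(-\delta,\min(y,0)),\qquad B=E_1\,\psi(T')\,T .
$$
Let $F=\psi((T')^-)$ and $\chi=(\epsilon_1-\epsilon_2)(\epsilon_3-\epsilon_4)$. By symmetry among sites,
$$
B=E_1F(\chi-\delta)+O(N^{-1}).
$$
We expand the right side at $\theta=0$. Since $|F|\le\delta$, the second order remainder is $O(\delta w)$. The term of order zero is $(\rho(t)-\rho(s)-\delta)E_0F$.

The term of order one is the linear combination, prescribed by (\ref{derivative}), of the averages $E_0FY^-_{ab}K_{ab}$. Here $K_{ab}$ is the mean of $(\chi-\delta)\epsilon_a\epsilon_b$ given the genealogy of ten replicas. Since $|F|\le|(T')^-|$, we have $E_0|FY^-_{ab}|\le Cw$. Thus an error $O(\delta)$ in $K_{ab}$ costs only $O(\delta w)$, and we shall compute $K_{ab}$ to this precision.

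Write $a\sim b$ if $a=b$ or $Q_{ab}>t$. Given the positions $\xi_t^1,\dots,\xi_t^{10}$ of the scalar diffusions, spins in different classes of $\sim$ are independent. The conditional mean of $\chi\epsilon_a\epsilon_b$ is therefore a function $\Theta(\xi_t^1,\dots,\xi_t^{10})$, given by a signed sum of four products of functions of one variable. Each factor is obtained from $\tanh$ by a bounded number of products and transition operators, so $\Theta$ is bounded in $C_b^2$. By It\^o's formula,
$$
K_{ab}=E\,\Theta(\xi_s^1,\dots,\xi_s^{10})+O(\delta).
$$
The first eight arguments now have a common value $y$. If neither $a$ nor $b$ is equivalent to $1$ or $2$, the factor $\epsilon_1-\epsilon_2$ is independent of the others, with mean $f_y(t,y)-f_y(t,y)$. Then $\Theta=0$. The same applies to $3$ and $4$.

Hence, up to exchanging $a$ and $b$, we are left with the cases $a\sim i\in\{1,2\}$ and $b\sim j\in\{3,4\}$. In these cases $\Theta$ is $(-1)^{i+j}$ times a product of two factors, one for $a$ and one for $b$. The factor for $a$ is
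\begin{align*}
k(y)&=1-f_y(t,y)^2&&\text{if }a=i,\\
k_{t'}(y)&=E\bigl(f_y(t',\xi_{t'})^2\,\big|\,\xi_t=y\bigr)-f_y(t,y)^2&&\text{if }a\ne i,\ Q_{ai}=t'>t,
\end{align*}
and similarly for $b$. Moreover, the replicas $a,b,5,6,7,8$ have the same genealogy as $i,j,5,6,7,8$. So the conditional mean of $FY^-_{ab}$ is $E_0FY^-_{ij}$.

Let us collect the coefficients for fixed $i,j$, by using (ii).
\begin{itemize}
\item The pair $(i,j)$ has coefficient $1$.
\item The pair $(i,9)$ has coefficient $-8$, and $Q_{j9}=t'>t$ has probability $\nu(dt')/8$. The same holds with $i$ and $j$ exchanged.
\item The pair $(9,10)$ has coefficient $36$. Each of the two ways of attaching it to $i,j$, at levels $t',t''>t$, has probability $\nu(dt')\nu(dt'')/72$.
\end{itemize}
Apart from the sign $(-1)^{i+j}$, the total is
$$
\Bigl(k(y)-\int_{(t,1]}k_{t'}(y)\,\nu(dt')\Bigr)^2=f_{yy}(t,y)^2,
$$
by the scalar case of (\ref{hess}). Its average over $y=\xi_s$ is $\rho'(t)/\beta^2+O(\delta)$. Summing over $i,j$, we find that the term of order one equals
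$$
\frac\tau{\beta^2}\,\rho'(t)\,E_0FT^-+O(\delta w).
$$
By (\ref{remainder}), $E_0FT^-=B+O(\delta w+N^{-1})$. We have proved
\begin{equation}\label{second}
\Bigl|\Bigl(1-\frac\tau{\beta^2}\rho'(t)\Bigr)B\Bigr|
\le C\Bigl(\delta w+\frac1N\Bigr)+\delta\,|\rho(t)-\rho(s)-\delta| .
\end{equation}
For general $x$, the quantity $B$ is defined through the branching copies of (iii), and (\ref{second}) holds by continuity.

\emph{Step 4. Conclusion at a minimizer.} Let now $x$ be a minimizer, and $s,t\in\supp\nu$. By (\ref{fixed}), $|\rho(t)-\rho(s)-\delta|\le Cw$. Since $|\rho''|\le C$, this gives
$$
|\rho'(t)-1|\le C\Bigl(\delta+\frac w\delta\Bigr),\qquad
1-\frac\tau{\beta^2}\rho'(t)\ge\frac c{\beta^2}-C\Bigl(\delta+\frac w\delta\Bigr).
$$
Fix $\varepsilon_1>0$ so that the last expression is at least $c/(2\beta^2)$ whenever $\delta\le\varepsilon_1c$ and $w\le\varepsilon_1c\delta$. In that case (\ref{second}) implies
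\begin{equation}\label{B}
|B|\le\frac Cc\Bigl(\delta w+\frac1N\Bigr).
\end{equation}
Let $\cF_t$ refer to the path shared by the odd replicas. Given $\cF_t$, the variables $T$ and $T'$ are independent, with mean $D_{st}$. Thus $B=E\psi(T')D_{st}$, and $|B|\le\delta E|D_{st}|\le2\delta^2$. This shows that (\ref{B}) holds also when $w>\varepsilon_1c\delta$. So it holds for all $\delta\le\varepsilon_1c$.

Since $D_{st}\ge-\delta$, we have $\psi(D_{st})D_{st}=(D_{st})_-^2$. Hence
\begin{equation}\label{almost}
E(D_{st})_-^2\le B+E|T'-D_{st}|\,|D_{st}| .
\end{equation}
Given $\cF_t$, the vectors $\sigma^5-\sigma^6$ and $\sigma^7-\sigma^8$ are independent, with mean $\Delta$ and covariance $\Gamma_s+\Gamma_t$. By (\ref{contact}) and (\ref{noise}),
\begin{align*}
E(T'-D_{st})^2&=N^{-2}E\bigl(2\Delta\cdot(\Gamma_s+\Gamma_t)\Delta+\Tr(\Gamma_s+\Gamma_t)^2\bigr)\\
&\le4\gamma\delta+8\gamma\sqrt{\bar v}+4\gamma^2 .
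\end{align*}
As $ED_{st}^2\le4\bar v$, Young's inequality bounds the last term of (\ref{almost}) by $\bar v/256+C(\gamma\delta+\gamma^2)$. Finally, choose $\varepsilon_0\le\varepsilon_1$ so small that the coefficient of $\bar v$ in (\ref{B}) is at most $1/256$. Since $1/L\le\gamma^2$, we obtain (\ref{rigid}).
\end{proof}

\section{The Parisi functional near the origin}

The estimates of Section 4 deteriorate where $x$ is small. The following lemma will allow us to treat this region.

\begin{lemma}\label{curvature}
For $h=0$ and every order parameter $x$, we have $\rho(0)=0$ and
$$
\kappa s-Cx(s)\le\rho''(s)\le Cs\qquad\text{for almost all }s\in[0,1].
$$
\end{lemma}

\begin{proof}
Since $f$ is even in $y$, we have $\rho(0)=0$ and $|f_{yyy}|\le C|y|$. The upper bound follows from (\ref{rho}) and $E\xi_s^2\le Cs$. For the lower bound we must show that $Ef_{yyy}^2\ge\kappa s$.

Let $\mathcal L=\partial_s+\frac{\beta^2}2\partial_y^2+\beta^2xf_y\partial_y$. The function $-f_{yyy}$ is annihilated by $\mathcal L+3\beta^2xf_{yy}$, vanishes at $y=0$, and has final value $\phi(y)=2\tanh y/\cosh^2y$. For $y>0$, the Feynman-Kac formula gives
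$$
-f_{yyy}(s,y)\ge E\bigl(\phi(\xi_1)\,1_{\{\xi>0\text{ on }[s,1]\}}\,\big|\,\xi_s=y\bigr).
$$
On $y>0$ we have $|\phi''|\le8\phi$. Also $|f_y\phi'|\le4\phi$, because $0\le f_y\le\min(y,1)\le2\tanh y$. Therefore $\mathcal L(e^{8\beta^2s}\phi)\ge0$. By stopping at the origin, and by oddness, we get $|f_{yyy}(s,y)|\ge e^{-8\beta^2}|\phi(y)|$.

The event $\beta^2+1\le\beta W_s/\sqrt s\le\beta^2+2$ has a probability independent of $s$. On it, $\sqrt s\le\xi_s\le2\beta^2+2$, so that $\phi(\xi_s)\ge\kappa\sqrt s$.
\end{proof}

As a first consequence, we bound the cost of the constraint $x\ge\lambda$. The fifth order is known from \cite{AL}, see also \cite{Pei}. We give a short proof of the upper bound, which does not use the structure of the Parisi measure.

\begin{lemma}\label{fifth}
For $h=0$ and $0<\lambda<1$, we have $0\le P_\lambda-P\le C\lambda^5$.
\end{lemma}

\begin{proof}
Let $x_0$ minimize $\cP$ on $\cX_0$, and let $t$ be its quantile at $\lambda$. If $t=0$, then $x_0\in\cX_\lambda$ and there is nothing to prove. Otherwise, put $\dot x=\max(\lambda-x_0,0)$ and $x_\theta=x_0+\theta\dot x$, for $0\le\theta\le1$. Let $F_\theta(s)=\rho(s)-s$, computed for $x_\theta$.

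The optimality conditions of Section 3, at $c=\beta^2$, give $F_0(t)=0$ and $U(t)\le U(0)$. Since also $F_0(0)=0$,
$$
0\le\int_0^tF_0(s)\,ds=-\frac12\int_0^ts(t-s)F_0''(s)\,ds .
$$
On $[0,t)$ we have $x_\theta\le\lambda$. Lemma~\ref{curvature} therefore implies $t\le C\lambda$, and then $|F_\theta''|\le C\lambda$ on $[0,t]$. By Rolle's theorem, $|F_0'(0)|\le C\lambda^2$.

Next, $F_\theta'(0)=\beta^2f_{yy}(0,0)^2-1$, and
$$
\partial_\theta f(0,y)=\frac{\beta^2}2\int_0^t\dot x(s)\,E\bigl(f_y(s,\xi_s)^2\,\big|\,\xi_0=y\bigr)\,ds
$$
has norm at most $C\lambda^2$ in $C_b^2$. Hence $|F_\theta'(0)|\le C\lambda^2$, and $|F_\theta|\le C\lambda^3$ on $[0,t]$. By (\ref{variation}), $\cP(x_1)-\cP(x_0)\le C\lambda\cdot t\cdot\lambda^3\le C\lambda^5$. Since $x_1\in\cX_\lambda$, the lemma follows.
\end{proof}

\section{The rate of convergence of the free energy}

Let $1/N\le\lambda<1$ and $c>0$, and let $x$ minimize $G(c,\cdot)$ on $\cX_\lambda$. We estimate $V=\int_\lambda^1v(q(u))\,du$ by splitting $(\lambda,1]$ into the intervals
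$$
I_m=(m,2m]\cap(\lambda,1],\qquad m=\lambda,2\lambda,4\lambda,\dots,\quad m<1.
$$
There are at most $C\log N$ of them. Fix $\delta>0$, and a small constant $\eta\in(0,1)$ to be chosen.

Consider one value of $m$, and put $s_m=q(\min(2m,1))$. Then $q(I_m)\subset[0,s_m]$, and $x<2m$ on $[0,s_m)$. By Lemma~\ref{curvature}, there is $C_1$ such that $F(s)=\rho(s)-s$ satisfies $F''\ge\kappa s/2$ on the possibly empty interval $[C_1m,s_m]$. Any subinterval on which $|F|\le e$ has length at most $Ce^{1/3}$. Indeed, if its length is $l$, then $F''\ge\kappa l/4$ on its upper half, and a second difference gives $\kappa l^3/64\le4e$.

We now divide $[0,s_m]$ into cells of two kinds. Their inverse images under $q$ divide $I_m$ into intervals, to which Lemma~\ref{cell} applies.

For $e=2^im^3\le1$, with $i\ge0$, the part of $[C_1m,s_m]$ where $e<|F|\le2e$ consists of at most four intervals, by convexity. We cut them into at most $C\eta^{-1}e^{-1/6}$ cells of length at most $\eta\sqrt e$. Summing over $e$, we have at most $C\eta^{-1}m^{-1/2}$ cells of this first kind. If $q(u)$ belongs to one of them, then (\ref{fixed}) gives
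$$
\eta^2e\le C\eta^2\bigl(v(q(u))+V+N^{-1}\bigr).
$$
By (\ref{cell0}), the contribution to $V$ of all these cells, for all $m$, is at most
\begin{equation}\label{outer}
\frac{C\log N}{\eta L\lambda^{3/2}}+C\eta^2\bigl(V+N^{-1}\bigr).
\end{equation}
We fix $\eta$ so that $C\eta^2\le1/4$.

Since $|F|\le1$, what remains of $[0,s_m]$ is its part below $C_1m$, and the part of $[C_1m,s_m]$ where $|F|\le m^3$. These form at most three intervals, of total length at most $Cm$. We cut them into at most $C(1+m/\delta)$ cells of length at most $\delta$. By (\ref{cell0}), the contribution of all the cells of this second kind is at most
\begin{equation}\label{inner}
C\Bigl(\frac{\log N}{L\lambda}+\frac{(\log N)^2}{L\delta}+\delta^2\Bigr).
\end{equation}
If $\delta\le\varepsilon_0c$, we can use instead (\ref{cellK}) and (\ref{rigid}). Since $|I_m|\gamma\delta\le\delta/\sqrt L$ and $|I_m|\gamma^2\le1/(Lm)$, the term $\delta^2$ in (\ref{inner}) is then replaced by
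$$
\frac{\delta\log N}{\sqrt L}+\frac\delta cV .
$$
We fix $\varepsilon\le\varepsilon_0$ so that the resulting coefficient of $V$ is at most $1/4$ for $\delta\le\varepsilon c$. After absorbing the terms in $V$, and writing $\Lambda=\log N$, we arrive at
\begin{equation}\label{V}
V(c)\le\frac{C\Lambda}{L\lambda^{3/2}}+\frac{C\Lambda^2}{L\delta}+C\times
\begin{cases}
\delta^2&\text{for every }\delta>0,\\
\Lambda\delta/\sqrt L&\text{for }0<\delta\le\varepsilon c.
\end{cases}
\end{equation}

It remains to integrate over $c\in(0,\beta^2)$. The range $c\le1/N$ contributes at most $4/N$. On the rest, the first term of (\ref{V}) contributes at most $C\Lambda^2/(N\lambda^{3/2})$. For the other two terms, let $c_0=N^{-1/4}\Lambda^{1/2}$.

If $c\le c_0$, we take $\delta=(\Lambda^2/L)^{1/3}$ in the first alternative. This contributes at most a constant times
$$
\int_0^{c_0}\frac{\Lambda^{4/3}}{(Nc)^{2/3}}\,dc=3N^{-3/4}\Lambda^{3/2}.
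$$
If $c>c_0$, we take $\delta=\min(\varepsilon c,\Lambda^{1/2}L^{-1/4})$ in the second alternative. This contributes at most a constant times
$$
\int_{c_0}^{\beta^2}\Bigl(\frac{\Lambda^2}{Nc^2}+\frac{\Lambda^{3/2}}{(Nc)^{3/4}}\Bigr)dc\le CN^{-3/4}\Lambda^{3/2}.
$$
By (\ref{sum}), we have proved the following result on fractional moments.

\begin{theorem}\label{fractional}
For $h=0$, $\beta>0$ and $1/N\le\lambda<1$,
$$
0\le P_\lambda-\varphi_N(\lambda)\le
C\Bigl(\frac{(\log N)^{3/2}}{N^{3/4}}+\frac{(\log N)^2}{N\lambda^{3/2}}\Bigr).
$$
\end{theorem}

To reach $\lambda=0$ we use a theorem of Chen \cite{C}. If $z$ is a standard Gaussian vector, and $F$ is convex and Lipschitz, then $\lambda\mapsto\lambda^{-1}\log Ee^{\lambda F(z)}$, with the value $EF(z)$ at $\lambda=0$, is convex. This applies to $\log Z_N$ as a function of $J$. For $\lambda<1/2$ we get
$$
p_N\ge2\varphi_N(\lambda)-\varphi_N(2\lambda)\ge2\varphi_N(\lambda)-P_{2\lambda},
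$$
and, since $P_\lambda\ge P$,
$$
P-p_N\le2\bigl(P_\lambda-\varphi_N(\lambda)\bigr)+(P_{2\lambda}-P).
$$
For large $N$ take $\lambda=N^{-3/20}$. Then $\lambda^5=N^{-3/4}$ and $N^{-1}\lambda^{-3/2}=N^{-31/40}$. Theorem~\ref{fractional} and Lemma~\ref{fifth} now give our main result, the remaining values of $N$ being covered by the constant.

\begin{theorem}\label{main}
Consider the Sherrington-Kirkpatrick model at zero external field. For every $\beta>0$ there is a constant $C$ such that, for all $N\ge2$,
$$
0\le\min_{x\in\cX_0}\cP(x)-\frac1NE\log Z_N\le C\,\frac{(\log N)^{3/2}}{N^{3/4}} .
$$
In particular, $N^{2/3}(P-p_N)\to0$.
\end{theorem}

\section{Conclusion and outlook}

Theorem~\ref{main} excludes a correction of order $N^{-2/3}$ to the free energy density at zero field, at every fixed positive temperature. It also constrains the internal energy. The integral of $\partial_\beta(P-p_N)$ over a fixed interval of inverse temperatures is $O(N^{-3/4}(\log N)^{3/2})$. Hence the correction to the energy density cannot keep one sign, and stay above a fixed multiple of $N^{-2/3}$ in size, throughout such an interval.

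In the opposite direction, the convexity of $\varphi_N$ and Lemma~\ref{fifth} give
$$
P-p_N\ge\frac\lambda{2N}\Var(\log Z_N)-C\lambda^5 .
$$
According to the preprint \cite{O}, the variance is of order $N^{1/3}$ for $\beta>1$. Given that result, a small multiple of $N^{-1/6}$ for $\lambda$ yields $P-p_N\ge\kappa N^{-5/6}$. The true exponent, if it exists, then lies between $3/4$ and $5/6$.

We conjecture the value $4/5$, on the following purely heuristic ground. An approximation with $k$ steps of replica symmetry breaking has an error of order $k^{-4}$. If each step carries a finite size cost of order $1/N$, the two effects balance at $k=N^{1/5}$. A proof along the present lines would require at least a higher order version of the expansion in Section 5, and a better bound than (\ref{noise}).

Two other problems are left open. Our cavity estimates are not uniform in $\beta$, so Theorem~\ref{main} says nothing about the ground state energy. In a nonzero field, it would be interesting to improve Theorem~\ref{field} to $o(N^{-1/2})$, so as to make the correction negligible with respect to the fluctuations from sample to sample.

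\begin{thebibliography}{99}

\bibitem{SK} D. Sherrington and S. Kirkpatrick, \textit{Solvable model of a spin-glass}, Phys. Rev. Lett. \textbf{35}, 1792 (1975).

\bibitem{P} G. Parisi, \textit{A sequence of approximated solutions to the S-K model for spin glasses}, J. Phys. A \textbf{13}, L115 (1980).

\bibitem{GT} F. Guerra and F. L. Toninelli, \textit{The thermodynamic limit in mean field spin glass models}, Commun. Math. Phys. \textbf{230}, 71 (2002).

\bibitem{G} F. Guerra, \textit{Broken replica symmetry bounds in the mean field spin glass model}, Commun. Math. Phys. \textbf{233}, 1 (2003).

\bibitem{T} M. Talagrand, \textit{The Parisi formula}, Ann. of Math. \textbf{163}, 221 (2006).

\bibitem{ASS} M. Aizenman, R. Sims and S. L. Starr, \textit{Extended variational principle for the Sherrington-Kirkpatrick spin-glass model}, Phys. Rev. B \textbf{68}, 214403 (2003).

\bibitem{Grev} F. Guerra, \textit{Mathematical aspects of mean field spin glass theory}, arXiv preprint (October 2004).

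\bibitem{B} A. Billoire, \textit{Numerical estimate of the finite-size corrections to the free energy of the Sherrington-Kirkpatrick model using Guerra-Toninelli interpolation}, Phys. Rev. B \textbf{73}, 132201 (2006).

\bibitem{ABMM} T. Aspelmeier, A. Billoire, E. Marinari and M. A. Moore, \textit{Finite-size corrections in the Sherrington-Kirkpatrick model}, J. Phys. A \textbf{41}, 324008 (2008).

\bibitem{AL} P. M. Aronow and P. Lopatto, \textit{Quantitative Parisi formulas and fluctuations in the Sherrington-Kirkpatrick model}, arXiv:2609.09103.

\bibitem{Tbook} M. Talagrand, \textit{Mean Field Models for Spin Glasses}, Volumes I and II, Springer (2011).

\bibitem{KN} S. Kusuoka and S. Nakajima, \textit{A quantitative replica-symmetric bound for Sherrington-Kirkpatrick model in the entire de Almeida-Thouless region}, arXiv:2608.23413.

\bibitem{C} W.-K. Chen, \textit{A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses}, arXiv:2311.08351.

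\bibitem{AT} J. R. L. de Almeida and D. J. Thouless, \textit{Stability of the Sherrington-Kirkpatrick solution of a spin glass model}, J. Phys. A \textbf{11}, 983 (1978).

\bibitem{AC} A. Auffinger and W.-K. Chen, \textit{On properties of Parisi measures}, Probab. Theory Related Fields \textbf{161}, 817 (2015).

\bibitem{JT} A. Jagannath and I. Tobasco, \textit{A dynamic programming approach to the Parisi functional}, Proc. Amer. Math. Soc. \textbf{144}, 3135 (2016).

\bibitem{BS} E. Bolthausen and A.-S. Sznitman, \textit{On Ruelle's probability cascades and an abstract cavity method}, Commun. Math. Phys. \textbf{197}, 247 (1998).

\bibitem{Pan} D. Panchenko, \textit{The Sherrington-Kirkpatrick Model}, Springer (2013).

\bibitem{BrL} H. J. Brascamp and E. H. Lieb, \textit{On extensions of the Brunn-Minkowski and Pr\'ekopa-Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. \textbf{22}, 366 (1976).

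\bibitem{Hop} A. Ali, J. Boursier, H.-B. Chen, F.-H. Ho, V. Issa and J.-C. Mourrat, \textit{Free energy of the Hopfield model}, arXiv:2611.03306.

\bibitem{Pei} Y. R. Pei, \textit{Upper deviations of the Sherrington-Kirkpatrick free energy: the fifth-order law and the onset of constrained Parisi measures}, arXiv:2610.06480.

\bibitem{O} OpenAI, \textit{The low-temperature Sherrington-Kirkpatrick free-energy limiting law}, preprint, github.com/openai/math (September 2026).

\end{thebibliography}

\end{document}
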